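# The collisionless shock and its transition layers: long-time asymptotics of KdV on the whole line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For generic Schwartz data, the long-time behaviour of the Korteweg–de Vries equation is known in four disjoint regions. We determine it in the gaps between them, and so obtain leading-order asymptotics for every real $x$. Between the Painlevé region and the collisionless shock, the solution is a linear ramp carrying an explicit train of solitary pulses. From there a single cnoidal formula holds all the way to the dispersive region. We deduce soliton resolution in $L^\infty(\mathbb R)$ with the sharp rate and constant, and find the scale at which the Zakharov–Manakov formula fails. We also show that the same shock profile governs the modified Camassa–Holm equation.

## 1. Introduction

Let $q$ solve
$$q_t-6qq_x+q_{xxx}=0$$
with real Schwartz initial data. Let $R,T$ be the right reflection coefficient and the transmission coefficient of $-\partial_x^2+q(\cdot,0)$, and let $-\kappa_j^2$ be its eigenvalues. We assume that the data are *generic*, meaning $T(0)=0$. Then
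$$R(0)=-1,\qquad |T(k)|^2=c_0^2k^2+O(k^4),\qquad c_0>0 .$$
For $x<0$ put $k_0=\sqrt{-x/(12t)}$. Put $\nu(k)=-\frac1{2\pi}\log|T(k)|^2$ and $\nu=\nu(k_0)$.

### Known results

Fix $\varepsilon,M>0$ and let $t\to+\infty$.

1. **Soliton region, $x\ge\varepsilon t$.** Here $q=q_{\rm sol}+O(t^{-n})$ for every $n$, where $q_{\rm sol}$ is a sum of solitons with speeds $4\kappa_j^2$. This goes back to Šabat and Tanaka; see [GT].

2. **Dispersive region, $x\le-\varepsilon t$.** The Zakharov–Manakov formula, in the form proved in [GT], is
$$q=\sqrt{\frac{4\nu k_0}{3t}}\,\sin\Theta+O(t^{-\alpha}),\qquad \tfrac12<\alpha<1,\tag{1.1}$$
where
$$\begin{aligned}\Theta={}&16tk_0^3-\nu\log(192tk_0^3)+\frac\pi4-\arg R(k_0)+\arg\Gamma(i\nu)\\&+4\sum_j\arctan\frac{\kappa_j}{k_0}-\frac1\pi\int_{-k_0}^{k_0}\log\frac{|T(s)|^2}{|T(k_0)|^2}\,\frac{ds}{s-k_0}.\end{aligned}$$

3. **Painlevé region, $|x|\le Mt^{1/3}$.** The solution is asymptotically self-similar [SA, DVZ].

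4. **Collisionless shock, $-x\asymp t^{1/3}(\log t)^{2/3}$.** Ablowitz and Segur [AS] predicted a modulated cnoidal wave here. Deift, Venakides and Zhou [DVZ] derived it from the Riemann–Hilbert problem.

These results leave transition layers uncovered. Gassot, Gérard and Miller [GGM] record this as open in 2026, and single out the layer between regions 3 and 4. For the layer between regions 4 and 2, see [LW]. Deift, Kriecherbauer and McLaughlin announced work on the KdV problem in lectures at SISSA in 2022; I know of no written account.

Xu, Yang and Zhang [XYZ] studied the analogues of regions 3 and 4 for the modified Camassa–Holm equation. They leave the same gaps and do not quantify the error in the shock.

### New results

For $x<0$ set
$$b_0=\sqrt{\frac{-x}{6t}},\qquad \tau=8tb_0^3,\qquad \tau_*=\tfrac23\log t+(\log t)^{1/3}\log\log t .$$
Define $H_{2n}=n!\,\Gamma(n+\frac32)$, $H_{2n+1}=n!\,\Gamma(n+\frac52)$, and
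$$p_j=\frac2\pi\,c_0^2b_0^2\,e^{\tau}H_j\,(6\tau)^{-j-3/2}.\tag{1.2}$$

For $0<a<k_0$ put $b=\sqrt{2k_0^2-a^2}$ and
$$w(k)=\sqrt{(k^2-a^2)(k^2-b^2)},\qquad \Omega=24t\int_0^a|w|,\qquad \Lambda=24t\int_a^b|w| .$$
Let $K,K',\operatorname{sn},\operatorname{dn}$ refer to the modulus $\varkappa=\sqrt{1-a^2/b^2}$. The parameter $a$ will be a root of
$$\Lambda=-\frac b{K'}\int_0^a\log|T(s)|^2\,\frac{ds}{|w(s)|}.\tag{1.3}$$

Finally, let $v$ be the Hastings–McLeod solution: $v''=sv+2v^3$, with $v\sim\operatorname{Ai}$ at $+\infty$.

**Theorem 1.** There are $\varepsilon_0,\tau_0>0$ such that the following hold for large $t$, uniformly in $|x|\le\varepsilon_0t$.

**(A)** For each fixed $M$ and $x\ge-Mt^{1/3}$,
$$q=(3t)^{-2/3}(v^2-v')\big(x/(3t)^{1/3}\big)+O(t^{-1}).$$

**(B)** For $x<0$ and $\tau_0\le\tau\le\tau_*$,
$$q=-\frac{x}{6t}\Big[1-2\sum_{0\le n\le\sqrt\tau}\operatorname{sech}^2\big(\tfrac12\log p_{2n}\big)+O(\tau^{-1/3})\Big].$$

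**(C)** For $x<0$ and $\tau\ge\tau_*$, equation (1.3) has a root with $tk_0a^2\ge1$. For any such root,
$$q=(b^2-a^2)\Big[2\operatorname{sn}^2\Big(K\Big(\frac\Omega\pi-\frac12\Big)\Big)-1+O\Big(\frac1\Omega+\frac1\Lambda\Big)\Big].$$
Moreover $\Omega\gtrsim(\log t)^{1/3}$, $\Lambda\asymp\log(t/|x|)$ and $b^2-a^2\asymp\sqrt{k_0\Lambda/t}$.

Together with items 1 and 2, this covers every real $x$. Relative to the amplitude, the errors in (B) and (C) tend to zero uniformly on $t^{1/3}\ll-x\ll t$.

The pulses in (B) do not come from eigenvalues. For fixed $n\ge0$, pulse $n$ is centred at
$$x=-\tfrac32t^{1/3}\Big[\tfrac23\log t+\big(2n+\tfrac56\big)\log\log t+O(1)\Big]^{2/3}.$$

**Corollary 2 (sharp soliton resolution).**
$$\lim_{t\to\infty}t^{1/2}\,\|q(\cdot,t)-q_{\rm sol}(\cdot,t)\|_{L^\infty(\mathbb R)}=\max_{k>0}\sqrt{4k\nu(k)/3}.$$

Thus the radiation eventually decays faster than the linear rate $t^{-1/3}$. For small data, the linear bound was proved on a long finite time interval in [IKT].

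**Corollary 3 (range of the Zakharov–Manakov formula).** For $t^{1/3}\log t\ll-x\ll t$,
$$q=\sqrt{\frac{4\nu k_0}{3t}}\Big[\sin\Big(\Theta+\frac{17\nu^2}{192\,tk_0^3}\Big)+o(1)\Big].$$
Hence the leading term of (1.1) remains valid for $-x\gg t^{1/3}(\log t)^{4/3}$, and fails on the scale $-x\asymp t^{1/3}(\log t)^{4/3}$.

Let $\mathcal Q(x,t)$ and $\mathcal E(x,t)$ denote the main term and the absolute error bound in Theorem 1, with the bound in (A) weakened to $t^{-1}\log^2t$.

**Theorem 4 (modified Camassa–Holm).** Let $u\in1+C^1([0,\infty);\mathcal S(\mathbb R))$ solve
$$m_t+\big(m(u^2-u_x^2)\big)_x=0,\qquad m=u-u_{xx}>0 .$$
Suppose that the potential (7.1) is generic. Then, uniformly for $|x-3t|\le t^{2/5}$,
$$u(x,t)=1-2\mathcal Q(x-3t,2t)+O\big(\mathcal E(x-3t,2t)\big).$$

Global existence is a hypothesis here. The critical speed $3$ corresponds to the speed $2$ of [XYZ] in a frame moving with unit speed. Our profiles and constants differ from those printed in their Theorem 2.3, which we do not use.

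### Method

We use the Deift–Zhou method [DZ] with the $g$-function of [DVZ]. The difficulty is that the elliptic curve degenerates at both ends of the shock, and the usual parametrix is not uniformly bounded. We control it by a maximum principle, and show that one constant conjugation restores a small-norm problem through both degenerations.

For (B) we use orthogonal polynomials of growing degree for the weight $\zeta^2e^{-\zeta^2}$. This adapts ideas from the birth of a cut in random matrix theory [BL, BLM] and from small-dispersion KdV [CG]. A related transition for Painlevé II was studied in [Bo].

## 2. Preliminaries

Constants may depend on the initial data. We write $\sigma_1,\sigma_3$ for the Pauli matrices, and set
$$J=\sigma_3\sigma_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad P_\infty=e^{\pi J/4}.$$
Thus $(1,1)=\sqrt2\,(1,0)P_\infty$. Open contours are oriented from left to right.

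### The Riemann–Hilbert problem

We recall standard scattering theory from [DT] and [GT, §2]. The function $R$ is Schwartz. With Jost solutions $f_\pm$, put $\mathbf m=(Tf_-e^{ikx},f_+e^{-ikx})$ in $\mathbb C_+$, and $\mathbf m(-k)=\mathbf m(k)\sigma_1$. Let $\theta=4tk^3+xk$. Then $\mathbf m=(1,1)+O(1/k)$, and
$$\mathbf m_+=\mathbf m_-\begin{pmatrix}1-|R|^2&-\bar Re^{-2i\theta}\\ Re^{2i\theta}&1\end{pmatrix}\quad\text{on }\mathbb R .$$
The poles satisfy $\operatorname{Res}_{i\kappa_j}\mathbf m_1=i\gamma_j^2e^{2i\theta(i\kappa_j)}\mathbf m_2(i\kappa_j)$, with constants $\gamma_j>0$. The solution is recovered from
$$\mathbf m_1\mathbf m_2=1+\frac{q}{2k^2}+o(k^{-2}),\qquad k\to i\infty .\tag{2.1}$$
By genericity, $\mathbf m_1=O(k)$ as $k\to0$ in $\mathbb C_+$.

Let $B=\prod_j\frac{k+i\kappa_j}{k-i\kappa_j}$ and replace $\mathbf m$ by $\mathbf mB^{-\sigma_3}$. The pole at $i\kappa_j$ moves to the second component. If $\varepsilon_0$ is small, its residue is $O(e^{-ct})$ times the first component. A triangular factor in a small fixed disc removes the pole and leaves a jump $I+O(e^{-ct})$ on the circle. We do the same at $-i\kappa_j$. Formula (2.1) is unchanged, and $R$ becomes $RB^{-2}$.

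Put $\ell=t^{-1/4}$. Cut off the Fourier transform of $RB^{-2}$ smoothly and evenly at scale $1/\ell$. Then add $e^{-k^2}$ times a polynomial with $O(t^{-\infty})$ coefficients, to restore the Taylor coefficients at $0$ up to order seven.

The result $r$ is entire and uniformly Schwartz on horizontal lines in $|\operatorname{Im}k|\le\ell$. On $\mathbb R$, for every $n$,
$$r-RB^{-2}=O\big(t^{-n}|k|^8(1+|k|)^{-n}\big).$$
Put $r^*(k)=r(-k)$ and $\rho=1-rr^*$. In the strip,
$$r=-1+O(k),\qquad \rho=c_0^2k^2(1+O(k^2)).\tag{2.2}$$

Call a term in a jump *negligible* if it is $O(t^{-n}(1+|k|)^{-n})$ for every $n$. The pole circles and the replacement of $RB^{-2}$ by $r$ produce negligible terms. Below, these terms are multiplied on each side by matrices of total size $t^{O(1)}(1+|k|^{-3})$. They therefore stay negligible, and we omit them from displayed jumps.

The jump on $\mathbb R$ now factors as $UL=\tilde L\rho^{\sigma_3}\tilde U$, where
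$$L=I+re^{2i\theta}e_{21},\qquad U=I-r^*e^{-2i\theta}e_{12}.$$
Here $e_{ij}$ are matrix units, and $\tilde L,\tilde U$ are obtained by dividing the off-diagonal entries by $\rho$. We use the lenses
$$\begin{aligned}\text{outer:}&\quad|\operatorname{Im}k|<\min\{\ell,(|\operatorname{Re}k|-b)/\sqrt3\},\\ \text{inner:}&\quad|\operatorname{Im}k|<\min\{\ell,a-|\operatorname{Re}k|\}.\end{aligned}$$
Opening the outer lens means multiplying $\mathbf m$ by $L^{-1}$ in its upper half and by $U$ in its lower half. For the inner lens we use $\tilde U^{-1}$ and $\tilde L$.

Suppose we then multiply by $e^{i(G-\theta)\sigma_3}$ for a scalar function $G$. The jumps on the lens boundaries become $L,U,\tilde U,\tilde L$ with $\theta$ replaced by $G$. On real intervals where no lens is opened, the jump is
$$\begin{pmatrix}\rho e^{i(G_+-G_-)}&-r^*e^{-i(G_++G_-)}\\ re^{i(G_++G_-)}&e^{-i(G_+-G_-)}\end{pmatrix}.\tag{2.3}$$
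We call the resulting vector $\tilde{\mathbf m}$. It still satisfies (2.1).

### Comparison with a parametrix

**Lemma 5.** Let $\tilde{\mathbf m}$ and a matrix $P$ with $\det P=1$ be analytic off a union $\Sigma$ of boundedly many segments, non-vertical rays and circles. Let $0<\delta\le d\le b$ and $\gamma>0$, with $\gamma^2\delta\lesssim d$. Put $E=\tilde{\mathbf m}P^{-1}/\sqrt2$, and assume:

* $E$ is bounded and $E=(1,0)+O(1/k)$.
* As $k\to i\infty$, we have $P\to P_\infty$ and
$$2P_{11}P_{12}=1+\frac Q{2k^2}+o(k^{-2}),\qquad P_{11}P_{22}+P_{12}P_{21}=O(d/k).$$
* For a sufficiently small $\epsilon$, the jump $I+W$ of $E\gamma^{\sigma_3}$ satisfies
$$\|W\|_\infty\lesssim\epsilon,\qquad\int_\Sigma(1+|k|/b)^2|W|\,|dk|\lesssim\epsilon\delta .$$

Then $q=Q+O(\epsilon bd)$.

*Proof.* The vector $\hat E=(E_1,\gamma^{-2}E_2)$ has jump $I+W$. So $\hat E-(1,0)$ is the Cauchy integral of $\hat E_-W$. The Cauchy operators on such contours are uniformly bounded on $L^2$ [Da]. Hence $\|\hat E_--(1,0)\|_2\lesssim\epsilon\sqrt\delta$, and by Cauchy–Schwarz
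$$\int(1+|k|/b)|\hat E_-W|\,|dk|\lesssim\epsilon\delta .$$
Therefore $E=(1,0)+E^{(1)}/k+E^{(2)}/k^2+o(k^{-2})$, with $E^{(1)}=O(\epsilon d)$ and $E^{(2)}=O(\epsilon bd)$. Insert this in
$$\tfrac12\tilde{\mathbf m}_1\tilde{\mathbf m}_2=E_1^2P_{11}P_{12}+E_1E_2(P_{11}P_{22}+P_{12}P_{21})+E_2^2P_{21}P_{22}$$
and use (2.1). ∎

### The Airy model

Let $S=\sigma_1$ in $\mathbb C_+$ and $S=\sigma_3$ in $\mathbb C_-$. Let $\mathcal A(z)$ be the standard Airy parametrix [DKMVZ], multiplied on the right by $S$. With $\varphi=\frac43z^{3/2}$, its jumps are
$$\begin{pmatrix}e^{-\varphi}&1\\-1&0\end{pmatrix},\qquad\begin{pmatrix}1&e^{\varphi}\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-e^{\varphi}&1\end{pmatrix}.\tag{2.4}$$
The first is on $\mathbb R_+$. The other two are on curves ending at $0$ and lying in closed subsectors of the second and third quadrants, respectively.

The matrix $\mathcal A_0=z^{-\sigma_3/4}(I+i\sigma_1)S/\sqrt2$ has only the jump $J$ on $\mathbb R_+$. We have
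$$\mathcal A=O(1+|z|^{1/4}),\qquad Y:=\mathcal A_0^{-1}\mathcal A=I+O(|z|^{-3/2}),\qquad \det Y=1.$$

## 3. Proof of (A)

Open the outer lens with $b=0$, and take $G=\theta$. Put $z=(3t)^{1/3}k$ and $s=x/(3t)^{1/3}$.

Let $\Psi$ solve the matrix problem normalized to $I$, with the jumps $L,U$ for $r=-1$ on the four full rays. This is the Hastings–McLeod problem. It is solvable for all real $s$ [FIKN], and with $V=\int_s^\infty v^2$,
$$\Psi=I+\frac i{2z}\begin{pmatrix}-V&v\\-v&V\end{pmatrix}+\frac{(v^2-V^2)I-2(vV+v')\sigma_1}{8z^2}+O(z^{-3}).$$
The matrix $\Psi$ is uniformly bounded when $s$ is bounded below. For large $s$ this follows by moving the contours off the origin, which gives a small-norm problem.

Take $P=P_\infty\Psi$. The expansion gives $Q=(3t)^{-2/3}(v^2-v')$. By (2.2), $W=O(|k|e^{-ct|k|^3})$ on the sloping sides of the lens. The other jumps are negligible because $t\ell^3=t^{1/4}$. Apply Lemma 5 with $\gamma=1$ and with its parameters $b,d,\delta,\epsilon$ all equal to $t^{-1/3}$. ∎

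## 4. Proof of (C)

### Step 1. The parameters

Put $d=b-a$ and $\delta=\min(a,d)\asymp ad/b$. Directly from the definitions,
$$\Omega\asymp tba^2,\qquad\Lambda\asymp tbd^2,\qquad \Lambda|_{a=0}=\tau .$$
Since $\int_a^b|w|^{-1}=K/b$ and $\int_0^a|w|^{-1}=K'/b$, differentiation at fixed $x,t$ gives
$$\frac{d\Lambda}{d(a^2)}=-12t(b^2-a^2)\frac Kb,\qquad\frac{d\Omega}{d\Lambda}=-\frac{K'}K.\tag{4.1}$$
As $K\lesssim\log(2k_0/a)$, we get $0\le\tau-\Lambda\lesssim\Omega\log\tau$ whenever $tk_0a^2\ge1$.

The right side of (1.3) is an average of $-\log|T|^2$, and it equals $\log a^{-2}+O(1)$. Indeed, $\log(a^2/s^2)$ decreases in $s$, while $(b^2-s^2)^{-1/2}$ increases. So the average of $\log(a^2/s^2)$ lies between $0$ and its arcsine average, $\log4$.

At $tk_0a^2=1$, the right side of (1.3) is therefore $\frac23\log t+O(\log\tau)$, and the left side is $\tau-O(\log\tau)$. The left side is larger because $\tau\ge\tau_*$. As $a\to k_0$, it tends to $0$ and becomes the smaller one. So a root exists.

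Any root with $tk_0a^2\ge1$ satisfies $\tau-\frac23\log t\lesssim\Omega\log\tau$. Hence $\Omega\gtrsim(\log t)^{1/3}$. It also satisfies
$$e^{-\Lambda}\asymp a^2,\qquad b/a\lesssim\Lambda^{1/2},\qquad b\lesssim e^{-\Lambda/3},\qquad\Lambda\lesssim\log t,\qquad d\ll\ell .\tag{4.2}$$
For the second bound, use $b^2/a^2\asymp\Lambda/\Omega$ when $a\le b/2$. For the last, use $td^3\lesssim\Lambda$. The size statements in (C) follow. Set
$$\epsilon=\Omega^{-1}+\Lambda^{-1}\asymp(tb\delta^2)^{-1}.$$
This is small when $\varepsilon_0$ is small and $t$ is large.

### Step 2. The function $G$

Take $w\sim k^2$ at infinity, with cuts $\mathcal I=(-b,-a)\cup(a,b)$. Then $w<0$ on $(-a,a)$.

**Lemma 6.** Let $F$ be bounded and analytic in $\mathbb C_+$, and continuous up to $\mathbb R$ except at finitely many points. Suppose that on each cut its values lie in a fixed line through $0$. Then $\sup_{\mathbb C_+}|F|\le\sup_{\mathbb R\setminus\mathcal I}|F|$.

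*Proof.* By Schwarz reflection, $|F(\operatorname{Re}k+i|\operatorname{Im}k|)|$ is subharmonic in $\mathbb C_+\cup\mathcal I\cup\mathbb C_-$. Apply Lindelöf's maximum principle. ∎

Define $g=\theta+\int_\infty^k(12tw-\theta')$. This function is odd and analytic off $[-b,b]$, and $g-\theta=O(1/k)$.

On $(a,b)$ put $\varphi_b=24t\int_k^b|w|$ and $\varphi_a=\Lambda-\varphi_b$. Continue both into the first and fourth quadrants. Then
$$2ig=-i\Omega\pm\varphi_b\quad(\operatorname{Re}k>0,\ \pm\operatorname{Im}k>0),\qquad i(g_+-g_-)=\Lambda\ \text{ on }(-a,a).$$
The constant $-i\Omega$ is found by integrating from $g_+(0)+g_-(0)=0$. The maximum principle gives $|\operatorname{Im}(g-\theta)|\le\Lambda/2$.

Let $f=\log\rho+\Lambda'$, with $\Lambda'$ chosen so that $\int_{-a}^af/w=0$. By (1.3), $\Lambda'=\Lambda+O(t^{-\infty})$, so the difference produces only negligible terms. Put
$$h(k)=\frac{w(k)}{2\pi i}\int_{-a}^a\frac{f(s)\,ds}{w(s)(s-k)},\qquad G=g+ih .$$
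Then $h$ is odd, is $O(1/k)$ at infinity, and is bounded at the endpoints. Near $0$ in $\mathbb C_+$ it equals $\log k+O(1)$. Its jumps are $h_+-h_-=f$ on $(-a,a)$ and $h_++h_-=0$ on $\mathcal I$.

The boundary value $h_+$ is real on $\mathcal I$ and imaginary on $\mathbb R\setminus[-b,b]$. On $(-a,a)$ we have $|e^{h_+}|=e^{f/2}\asymp|k|/a$. Put $\Phi_1=k+\sqrt{k^2-a^2}$, so that $|\Phi_1|\asymp|k|+a$. Lemma 6, applied to $(e^h\Phi_1/k)^{\pm1}$, gives the uniform bound
$$|e^{h}|\asymp\frac{|k|}{|k|+a}\qquad\text{in }\mathbb C_+ .\tag{4.3}$$

### Step 3. The jumps

Open both lenses and form $\tilde{\mathbf m}$. The jump on $(-a,a)$ is now trivial. Moreover $\tilde{\mathbf m}$ is bounded at $0$, by (2.2), (4.3) and $\mathbf m_1=O(k)$. By symmetry it suffices to consider $\operatorname{Re}k\ge0$.

On $(a,b)$, the jump (2.3) equals
$$J_\Omega+\begin{pmatrix}O\big((k/a)^2e^{-\varphi_a}\big)&O(b)\\O(b)&O(e^{-\varphi_b})\end{pmatrix},\qquad J_\Omega=\begin{pmatrix}0&e^{i\Omega}\\-e^{-i\Omega}&0\end{pmatrix}.\tag{4.4}$$
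By (4.3), the upper jumps are $I+O(|re^{\varphi_b}|)$ on the outer lens and $I+O(|e^{\varphi_a}|)$ on the inner lens. The lower jumps have the same size at conjugate points.

In the first quadrant, $\varphi_b'=-\varphi_a'=24itw$. We also have:

* $\pi/12\le\arg w\le\pi/3$ on the sloping side of the outer lens;
* $0\le\arg w\le\pi/3$ on its horizontal side;
* $-\pi/4\le\arg(-w)\le0$ in the triangle with vertices $0,a,ia$.

So, as one leaves an endpoint $e\in\{a,b\}$ along its lens, $\operatorname{Re}\varphi_e$ decreases at a rate $\asymp t|w|$ on the sloping side. It does not increase on the horizontal side. Since $|w|\ge|k-e|^2$ on the sloping side, all horizontal sides are negligible.

Take discs of radius $c\delta$ about $\pm a$ and of radius $cd$ about $\pm b$, with $c$ small and fixed. On the cut and the sloping sides, $|w|\gtrsim b\delta$ outside the concentric discs of half the radius. The stronger bound $|w|\gtrsim bd$ holds there when $\operatorname{Re}k\ge(a+b)/2$. Hence, outside the discs, on the cut and the respective sloping side,
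$$|\operatorname{Re}\varphi_a|\gtrsim\frac{|k-a|}{\epsilon\delta},\qquad|\operatorname{Re}\varphi_b|\gtrsim\Lambda\frac{|k-b|}d .\tag{4.5}$$

### Step 4. The outer parametrix

Let $\mu(\xi)=b^2\operatorname{dn}^2(b\xi)$, so that $\mu'^2=4\mu(\mu-a^2)(b^2-\mu)$. Put
$$Q=a^2+b^2-2\mu,\qquad \beta=\Big(\frac{k^2-b^2}{k^2-a^2}\Big)^{1/4}.$$
Let $\psi_\pm$ solve the Lamé equation
$$-\psi''+Q\psi=k^2\psi,\qquad\psi_\pm(0)=\beta,\quad\psi_\pm'(0)=\pm ik/\beta .$$
Hermite's formulas are
$$\psi_+\psi_-=\frac{k^2-\mu}w,\qquad\frac{\psi_\pm'}{\psi_\pm}=\frac{-\mu'/2\pm ikw}{k^2-\mu}.\tag{4.6}$$
Both sides of the first solve $F'''=4(Q-k^2)F'+2Q'F$ with the same initial data. The second then follows from the Wronskian.

The quasimomentum is
$$\varpi(k)=\frac{bkw}{2K}\int_0^{2K/b}\frac{d\xi}{k^2-\mu(\xi)}=k+O(1/k).$$
It is odd, analytic off the cuts, bounded at the endpoints and real on $\mathbb R\setminus\mathcal I$. On $(a,b)$ its two boundary values are conjugate, with real part $\pi b/(2K)$.

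Fix $\xi$ by $b\xi=K(\frac12-\frac\Omega\pi)$, and put $\alpha=\mu'/(2\mu)$. Define
$$N=\frac1{\sqrt2}\begin{pmatrix}\psi_-&\psi_+\\[2pt] \dfrac{\psi_-'-\alpha\psi_-}{ik}&\dfrac{\psi_+'-\alpha\psi_+}{ik}\end{pmatrix}e^{i\varpi\xi\sigma_3}.$$
By (4.6), $N$ is regular at $0$, $\det N=1$ and $N(\infty)=P_\infty$. It has at most fourth-root singularities at the endpoints, and $N(-k)=\sigma_3N(k)\sigma_1$.

On $(a,b)$ we have $\beta_+=i\beta_-$, so $(\psi_-,\psi_+)$ has jump $i\sigma_1$. The choice of $\xi$ then gives $N_+=N_-J_\Omega$.

With $\tilde\mu=a^2b^2/\mu$, we have $\alpha^2=a^2+b^2-\mu-\tilde\mu\le d^2$. From (4.6),
$$2N_{11}N_{12}=\frac{k^2-\mu}w,\qquad2N_{21}N_{22}=-\frac{k^2-\tilde\mu}w,\qquad N_{11}N_{22}+N_{12}N_{21}=\frac{i\alpha k}w .\tag{4.7}$$
Thus $N$ satisfies the second hypothesis of Lemma 5 with $Q=Q(\xi)$. This is the main term in (C).

The following bound is the source of uniformity.

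**Lemma 7.** Let $\gamma^2=\mu/(ab)\in[a/b,b/a]$. Uniformly in $0<a<b$ and $\Omega$,
$$|\gamma^{-\sigma_3}N(k)|^2\lesssim\Big(1+\frac{d|k|}{|w|}\Big)\min\Big(1+\frac{|k|}a,\ \frac ba\Big).$$

*Proof.* Put $\Phi_2=w+idk$. This function is imaginary and nonzero on the upper sides of the cuts. The identity $w^2+d^2k^2=(k^2-ab)^2$ shows that it has no zeros in $\overline{\mathbb C_+}$, and that $|\Phi_2|=|k^2-ab|$ on $\mathbb R\setminus\mathcal I$.

On a cut, $ik/\beta^2$ is real, so $\psi_\pm/\beta$ is real. Each entry of $N$ therefore has constant argument modulo $\pi$ there. Hence Lemma 6 applies to $F=2wN_{1j}^2/\Phi_2$ and to $F/\Phi_1$.

On $\mathbb R\setminus\mathcal I$ we have $\psi_-=\overline{\psi_+}$. By (4.7),
$$|F|=\frac{|k^2-\mu|}{|k^2-ab|}\qquad\text{on }\mathbb R\setminus\mathcal I .$$
For $|k|\ge b$, this is at most $2\le2\gamma^2b/a$. For $|k|\le a$, it is at most $2\gamma^2$ if $a\le b/2$, and at most $3\le6\gamma^2$ otherwise. Lemma 6 now gives
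$$|F|\lesssim\gamma^2\min(1+|k|/a,\ b/a)\qquad\text{in }\mathbb C_+ .$$
This is the claim for the first row. The second row is identical, with $\tilde\mu/(ab)=\gamma^{-2}$ in place of $\gamma^2$. Symmetry gives the lower half-plane. ∎

Outside the discs we have $d|k|\lesssim|w|$, so the first factor in Lemma 7 is bounded there.

### Step 5. Local parametrices and the error

In the disc about $e\in\{a,b\}$, the relation $\frac43z_e^{3/2}=\varphi_e$ defines a conformal coordinate. On the two circles, $|\varphi_a|\asymp1/\epsilon$ and $|\varphi_b|\asymp\Lambda$, respectively.

Near $a$, put $\hat h=h\mp f/2$ in $\mathbb C_\pm$. This function has no jump to the left of $a$, and $\hat h_++\hat h_-=0$ to the right. Up to a factor $1+O(t^{-\infty})$,
$$e^{2iG}=\rho^{\mp1}e^{-i\Omega\mp\varphi_a-2\hat h}\qquad\text{in }\mathbb C_\pm .$$
The matrices $\Delta_a=e^{(\hat h+i\Omega/2)\sigma_3}$ and $\Delta_b=e^{(h+i\Omega/2)\sigma_3}$ are bounded in their discs, by (4.3). In those discs define, respectively,
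$$P=N\Delta_aY(z_a)\Delta_a^{-1},\qquad P=N\Delta_b\sigma_3Y(z_b)\sigma_3\Delta_b^{-1}.\tag{4.8}$$
Use symmetry at $-a$ and $-b$, and put $P=N$ elsewhere.

The matrices $N\Delta_a\mathcal A_0^{-1}$ and $N\Delta_b\sigma_3\mathcal A_0^{-1}$ have no jumps, and their singularities are removable. So $P=O(\Lambda^C)$ in the discs, by the maximum principle.

Compare (2.3) with (2.4). Inside each disc, the jumps of $P$ are those of $\tilde{\mathbf m}$ with two changes. The functions $r,r^*$ are replaced by $-1$. One diagonal entry on the cut, of size $O(e^{-c\Lambda})$, is replaced by $0$. By (2.2) and (4.2), both changes are $O(e^{-c\Lambda})$.

The matrix $W$ of Lemma 5 is obtained by conjugating the mismatches with $\gamma^{-\sigma_3}P$. Lemma 7, (4.4) and (4.5) give the following bounds.

* On the circle about $a$, of length $\asymp\delta$, we have $W=O(\epsilon)$.
* On the circle about $b$, of length $\asymp d$, we have $W=O(b/(a\Lambda))=O(\epsilon\delta/d)$.
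* Outside the discs, the inner lens and the $(1,1)$ entry of (4.4) contribute
$$O\big((1+|k-a|/\delta)^3e^{-c|k-a|/(\epsilon\delta)}\big).$$
* All other non-negligible contributions are $O\big(\Lambda^Ce^{-c\Lambda(1+|k-b|/d)}\big)$.

Since $d/\delta\lesssim\Lambda^{1/2}$, the third hypothesis of Lemma 5 holds. Also $\gamma^2\delta\le b\delta/a\lesssim d$. Hence $q=Q(\xi)+O(\epsilon bd)$, which is (C). ∎

## 5. Proof of (B)

### Step 1. Choice of the degree

Let $j\ge0$ be the first index with $p_j\le1$. Put $\varsigma=(-1)^j$ and $1/p_{-1}=0$. From (1.2),
$$p_0\asymp\tau^{-5/6}e^{\tau}t^{-2/3},\qquad p_{i+1}/p_i\lesssim(i+1)/\tau .\tag{5.1}$$
For $\tau_0\le\tau\le\tau_*$ it follows that
$$j\lesssim\tau^{1/3},\qquad b_0^2e^\tau\le e^{C\sqrt\tau},\qquad b_0\lesssim e^{-\tau/3}.\tag{5.2}$$
We prove (B) with the sharper error
$$\epsilon=\sqrt{j/\tau}+(j+1)^2/\tau\lesssim\tau^{-1/3}.$$

### Step 2. The function $G$

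In this section, $b$ denotes the root near $b_0$ of $6tb^2+j/b=-x$. Then
$$b=b_0(1+O(j/\tau)),\qquad8tb^3+2j=\tau+O(j^2/\tau).\tag{5.3}$$
With $w_0=\sqrt{k^2-b^2}\sim k$, put
$$g=4tw_0^3-\frac jbw_0,\qquad D=\frac k{w_0+ib},\qquad e^{iG}=e^{ig}D^j,\qquad\chi=\frac k{b+\sqrt{b^2-k^2}} .$$
Then $g-\theta=O(1/k)$ and $D(\infty)=1$. Also $D=-i\chi^{\pm1}$ in $\mathbb C_\pm$. Define $\varphi_b$ by
$$e^{\varphi_b}=\chi^{2j}\exp\Big(8t(b^2-k^2)^{3/2}+\frac{2j}b(b^2-k^2)^{1/2}\Big),\qquad \varphi_b(b)=0.$$
Then $e^{2iG}=\varsigma e^{\pm\varphi_b}$ in $\mathbb C_\pm$, and
$$\varphi_b'=-24tk\sqrt{b^2-k^2}\,\Big(1-\frac j{12tbk^2}\Big).$$
For $|k|\gtrsim b$, the last factor is $1+O(j/\tau)$, and its argument is nonnegative in the first quadrant. So the outer-lens estimates of §4 apply with $a=0$, $d=b$ and $\Lambda\asymp\tau$.

Open only the outer lens. The jump on $(-b,b)$ is
$$\begin{pmatrix}\rho e^{\varphi_b}&-\varsigma r^*\\ \varsigma r&e^{-\varphi_b}\end{pmatrix}.\tag{5.4}$$
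By (5.2), this is $\varsigma J+O(e^{-c\tau})$ outside discs of radius $cb$ about $0$ and $\pm b$.

### Step 3. A conformal coordinate at the origin

We seek an odd conformal map $\zeta(k)$ and a constant $\eta>0$ such that
$$c_0^2k^2e^{\varphi_b}=\eta^2\zeta^{2j+2}e^{-\zeta^2}.\tag{5.5}$$
Write $\omega=k^2/b^2$ and $\zeta^2=\frac32\tau\omega Z(\omega)$. Taking logarithms turns (5.5) into
$$\tfrac32\omega Z-\tfrac{j+1}\tau\log Z+\lambda=1-(1-\omega)^{3/2}+O(j/\tau).$$
Here $\lambda$ is an unknown constant. The last term is a given analytic function on $|\omega|<1/4$, real on the real axis.

Without the small terms, the solution is $\lambda=0$ and $Z=Z_0$, where $Z_0(0)=1$. The linearization $(\dot Z,\dot\lambda)\mapsto\frac32\omega\dot Z+\dot\lambda$ is an isomorphism from $H^\infty\times\mathbb C$ onto $H^\infty$. The implicit function theorem gives a solution $Z=Z_0+O((j+1)/\tau)$, real on the real axis.

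Thus $\zeta$ is conformal on $|k|\le cb$, and $|\zeta|^2\asymp\tau$ on the circle. Evaluating (5.5) at $k=0$ gives
$$\eta^2=4c_0^2b^2e^{8tb^3+2j}(6\tau Z(0))^{-j-1},\qquad2b\,\zeta'(0)=(6\tau Z(0))^{1/2}.$$
Define
$$\tilde p_j=\frac{\eta^2H_j}{4\pi b\,\zeta'(0)},\qquad\frac1{\tilde p_{j-1}}=\frac{\pi}{\eta^2H_{j-1}\,b\,\zeta'(0)},$$
with $1/\tilde p_{-1}=0$. By (1.2) and (5.3), $\tilde p_i=p_i(1+O(\epsilon))$ for $i=j-1,j$.

### Step 4. Orthogonal polynomials

Let $\pi_j$ be the monic orthogonal polynomials for $s^2e^{-s^2}$ on $\mathbb R$, and let
$$\Pi_j(\zeta)=\int_{\mathbb R}\frac{\pi_j(s)s^2e^{-s^2}}{\zeta-s}\,ds .$$
Write $j=2n+\iota$ with $\iota\in\{0,1\}$, and put $z=\zeta^2$. Then $\pi_j$ is $\zeta^\iota$ times the monic Laguerre polynomial in $z$ of degree $n$ and parameter $\iota+\frac12$. Its squared norm is $H_j$. We claim that on the circle
$$\pi_j=\zeta^j\Big(1+O\big(\tfrac{(j+1)^2}\tau\big)\Big),\qquad\Pi_j=H_j\zeta^{-j-1}\Big(1+O\big(\tfrac{(j+1)^2}\tau\big)\Big).\tag{5.6}$$

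The first estimate holds because the coefficient of $z^{n-i}$ is bounded by $(n(n+2))^i/i!$. For the second, Rodrigues' formula gives
$$\Pi_j=n!\,\zeta^{-j-1}\int_0^\infty s^{n+\iota+1/2}e^{-s}(1-s/z)^{-n-1}ds .$$
On $[0,|z|/2]$, use $|(1-s/z)^{-n-1}-1|\le e^{2(n+1)s/|z|}-1$. This gives the stated error. Deform the rest of the path by a semicircle, if necessary, so that it stays at distance at least $|z|/4$ from $z$. That part contributes $O((C\tau)^{n+3}e^{-c\tau})$. This proves (5.6).

The Fokas–Its–Kitaev matrix, in the normalization we need, is
$$X=\begin{pmatrix}\dfrac{\zeta^j\Pi_{j-1}}{H_{j-1}}&-\dfrac{2\pi i\varsigma\,\pi_{j-1}}{\eta^2H_{j-1}\zeta^{j}}\\[8pt] \dfrac{i\varsigma\eta^2}{2\pi}\zeta^j\Pi_j&\zeta^{-j}\pi_j\end{pmatrix}.$$
For $j=0$, the first row is $(1,0)$. The matrix $X$ has determinant $1$. By (5.5), its jump on the real axis is $I+\varsigma c_0^2k^2e^{\varphi_b}e_{21}$.

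Put $\hat k=\zeta/\zeta'(0)=k+O(k^3/b^2)$. On the circle, (5.6) gives
$$X=I+\frac{2ib\varsigma}{\hat k}\Big(\tilde p_je_{21}-\frac{e_{12}}{\tilde p_{j-1}}\Big)+O(\epsilon).$$
Let $p\lesssim1$ be the larger of $\tilde p_j$ and $1/\tilde p_{j-1}$. By (5.1), the smaller is $O(\sqrt{j/\tau})$. Hence
$$X=I+\mathcal N/\hat k+O(\epsilon),$$
where $\mathcal N=2ib\varsigma p\,e_{21}$ in the first case and $\mathcal N=-2ib\varsigma p\,e_{12}$ in the second.

### Step 5. The parametrix

Let
$$\vartheta=\frac\pi4-\frac{i\varsigma}4\log\frac{k-b}{k+b}.$$
Then $e^{\vartheta J}$ has jump $\varsigma J$ on $(-b,b)$ and tends to $P_\infty$. Let $F$ be its continuation from $\mathbb C_+$ to the central disc. We have
$$F=F(0)\Big(I+\frac{i\varsigma k}{2b}J+O(k^2/b^2)\Big),$$
where $F(0)=J$ for even $j$ and $F(0)=I$ for odd $j$. Define
$$A=\frac{F(0)\mathcal NF(0)^{-1}}{1+p},\qquad N=\Big(I+\frac Ak\Big)e^{\vartheta J},\qquad\mathcal G=\Big(I+\frac Ak\Big)F\Big(I-\frac{\mathcal N}{\hat k}\Big).$$
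Since $\mathcal N^2=0$ and $\frac{i\varsigma}{2b}\mathcal NJ\mathcal N=-p\mathcal N$, the polar part of $\mathcal G$ vanishes. So $\mathcal G$ is analytic and uniformly bounded in the central disc.

In that disc put $P=\mathcal GXF^{-1}e^{\vartheta J}$. Near $\pm b$ use (4.8) with $h=0$ and $\Omega=\pi j$. Elsewhere put $P=N$. Then $PN^{-1}=I+O(\epsilon)$ on all three circles.

In the central disc, the jump of $P$ is
$$\begin{pmatrix}c_0^2k^2e^{\varphi_b}&\varsigma\\-\varsigma&0\end{pmatrix}.$$
To compare it with (5.4), cancel the singular factor $D^{j\sigma_3}$ from both $P$ and $\tilde{\mathbf m}$.

We have $\eta^2H_j\lesssim\sqrt\tau$ and, if $j\ge1$, $(\eta^2H_{j-1})^{-1}\lesssim\sqrt\tau$. The functions $\pi_i,\Pi_i$ occurring in $X$ are $O(\tau^{C(j+1)})$. So $PD^{-j\sigma_3}=O(e^{C\sqrt\tau})$ throughout the disc. In particular $E$ is bounded.

By (2.2) and (5.2), the jumps of $PD^{-j\sigma_3}$ and $\tilde{\mathbf m}D^{-j\sigma_3}$ differ by $O(e^{-c\tau})$. Hence $W=O(e^{-c\tau})$ there. On the remaining arcs, $W=O(e^{-c\tau(1+|k|/b)})$ up to negligible terms, as in §4.

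Lemma 5, with $\gamma=1$ and $d=\delta=b$, gives $q=Q+O(\epsilon b^2)$.

### Step 6. The main term

The matrix $A$ is off-diagonal. Also $\sin2\vartheta=k/w_0$ and $\cos2\vartheta=-i\varsigma b/w_0$. Hence
$$2N_{11}N_{12}=\Big(1-\frac{A_{12}^2}{k^2}\Big)\frac k{w_0}-\frac{2i\varsigma bA_{12}}{kw_0},\qquad Q=b^2-2A_{12}^2-4i\varsigma bA_{12}.$$
Let $l\in\{j-1,j\}$ be the index that defines $p$. If $l$ is odd, then $A_{12}=0$ and $Q=b^2$. If $l$ is even, then $A_{12}=-2ib\varsigma p/(1+p)$, and
$$Q=b^2\Big(1-\frac{8p}{(1+p)^2}\Big)=b^2\Big(1-2\operatorname{sech}^2\big(\tfrac12\log\tilde p_l\big)\Big).$$
Replacing $b,\tilde p_l$ by $b_0,p_l$ costs $O(\epsilon b^2)$. By (5.1), the terms with $2n\ne l$ in the sum in (B) total $O(\epsilon)$. This proves (B), and completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

**Corollary 2.** By Theorem 1, for small $\varepsilon$,
$$\limsup_{t\to\infty}\ t^{1/2}\sup_{|x|\le\varepsilon t}|q|\lesssim\big(\sqrt\varepsilon\,\log(1/\varepsilon)\big)^{1/2}.$$
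The function $q_{\rm sol}$ is exponentially small for $x\le\varepsilon t$, and the region $x\ge\varepsilon t$ contributes nothing to the limit.

For $x\le-\varepsilon t$, use (1.1). The sine takes the value $1$ at values of $k_0$ tending to a maximizer of $k\nu(k)$. Now let $\varepsilon\to0$. ∎

**Corollary 3.** Write $b^2=k_0^2(1+\lambda)$ and $a^2=k_0^2(1-\lambda)$. In the stated range, $\lambda\to0$. The standard series for $K$ and for the nome give
$$\Lambda=6\pi tk_0^3\lambda^2\Big(1+\frac{3\lambda^2}{32}+O(\lambda^4)\Big),\qquad\frac{\pi K'}K=\log\frac8\lambda-\frac{5\lambda^2}{16}+O(\lambda^4).$$
Put $\hat\nu=\Lambda/(2\pi)$. Integrating the second identity in (4.1) from $\lambda=0$ gives
$$\Omega=\Xi(\hat\nu)+O\Big(\frac{\hat\nu^3}{(tk_0^3)^2}\Big),\qquad\Xi(s)=16tk_0^3-s\log\frac{192tk_0^3}s-s+\frac{17s^2}{192tk_0^3}.$$
The remainder is $o(1)$ because $-x\gg t^{1/3}\log t$.

By (1.3),
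$$K'(\Lambda-2\pi\nu)\longrightarrow-\int_0^1\frac{2\log s}{1-s^2}\,ds=\frac{\pi^2}4 .$$
Since $K'\sim\frac14\log(192tk_0^3/\nu)$, it follows that $\Omega=\Xi(\nu)-\pi/2+o(1)$. As $\varkappa\to0$, part (C) therefore becomes
$$q=-(b^2-a^2)\big(\sin\Omega+o(1)\big)=\sqrt{\frac{4\nu k_0}{3t}}\,\big(\cos\Xi(\nu)+o(1)\big).$$

As $k_0\to0$, the integral term of $\Theta$, with its prefactor, tends to $-\pi/2$. Also $\arg R\to\pi$, and $\arg\Gamma(i\nu)=\nu\log\nu-\nu-\pi/4+o(1)$. Hence
$$\Theta+\frac{17\nu^2}{192tk_0^3}=\Xi(\nu)+\frac\pi2+o(1)\pmod{2\pi}.$$
This proves the formula. The correction is $o(1)$ when $-x\gg t^{1/3}(\log t)^{4/3}$. For $-x=st^{1/3}(\log t)^{4/3}$, it tends to a nonzero constant times $s^{-3/2}$. ∎

## 7. Proof of Theorem 4

**Reduction to a Schrödinger potential.** Put $y=x-t-\int_x^\infty(m-1)\,dx'$. Then $dy=m\,dx-m(u^2-u_x^2)\,dt$. In the variables $(y,t)$, the Lax pair [Qi] is
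$$\Phi_y=\frac12\begin{pmatrix}-1/m&\lambda\\-\lambda&1/m\end{pmatrix}\Phi,\qquad\Phi_t=\begin{pmatrix}\lambda^{-2}&-(u-u_x)/\lambda\\(u+u_x)/\lambda&-\lambda^{-2}\end{pmatrix}\Phi .$$
Let $\lambda^2=1+4k^2$. Then $\psi=\Phi_2$ solves $-\psi_{yy}+q\psi=k^2\psi$, with the Schwartz potential
$$q=z_y+z+z^2,\qquad z=\frac1{2m}-\frac12>-\frac12 .\tag{7.1}$$
We have
$$-\partial_y^2+q+\tfrac14=(\partial_y-z-\tfrac12)^*(\partial_y-z-\tfrac12).$$
This operator has no $L^2$ kernel, so all $\kappa_j<\frac12$.

As $|y|\to\infty$, the time equation becomes $\psi_t=-2\psi_y/(1+4k^2)$. The Riemann–Hilbert problem of §2 therefore holds with the phase
$$k(y-2t)+\frac{8tk^3}{1+4k^2}.$$

**Asymptotics of $q$.** Fix $x$ with $|x-3t|\le t^{2/5}$. Let $y$ range over the window $|y-(x-t)|\le3\log^2t$.

The phase is the KdV phase at $(x-3t,2t)$ plus an odd function $\theta_1$. For $|k|\lesssim\ell$ we have $\theta_1=O(|k|\log^2t)$. Absorb $e^{2i\theta_1}$ into $r$. This leaves $\rho$ unchanged, and gives $r+1=O(|k|\log^2t)$ for $|k|\lesssim\ell$.

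In §3 this costs a factor $\log^2t$. In §§4 and 5 it costs nothing. There $b\lesssim t^{-3/10}\ll\ell$, so on $|k|\lesssim b$ we still have $r+1=O(e^{-c\Lambda})$ and $r+1=O(e^{-c\tau})$, respectively.

On the upper horizontal sides, the full phase has imaginary part $\gtrsim t\ell^3$, so the horizontal jumps remain negligible. The poles remain negligible because $\kappa_j<\frac12$. Hence
$$q(y,t)=\mathcal Q+O(\mathcal E)$$
throughout the window, where $\mathcal Q,\mathcal E$ are evaluated at the fixed point $(x-3t,2t)$.

**Recovering $m$.** By (7.1), $z_y=q-z-z^2$ and $z>-\frac12$. Replace $q$ by its maximum and by its minimum on the window. Compare $z$ with the corresponding solutions started from $+\infty$ and from $-\frac12$ at the left end.

Both converge exponentially to equilibria $\mathcal Q+O(\mathcal E+\mathcal Q^2)$, and $\mathcal Q^2\lesssim\mathcal E$. Therefore
$$m=1-2\mathcal Q+O(\mathcal E)\qquad\text{for }|y-(x-t)|\le2\log^2t .\tag{7.2}$$

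**Returning to $x$.** At $k=i/2$, the Jost solution is $f_-=\exp(y/2+\int_{-\infty}^yz)$. Hence the original vector $\mathbf m$ satisfies
$$x(y,t)-t-y=-2\int_y^\infty z=2\log\mathbf m_1(i/2).$$
Choose the pole discs to avoid $\pm i/2$. The Cauchy representation in the proof of Lemma 5 and the bounds on the parametrices give $\tilde{\mathbf m}(i/2)=(1,1)+o(1)$. The diagonal factors relating $\tilde{\mathbf m}$ to $\mathbf m$ are $t^{O(1)}$, as are their inverses. So $x(y,t)-t-y=O(\log t)$.

Thus (7.2) holds within distance $\log^2t$ of the point $x$. Finally, $u=\frac12e^{-|\cdot|}*m$. Since $m>0$, the remaining part of this convolution is $O(e^{-\log^2t}\sup u)$. The conserved norm $\|u-1\|_{H^1}$ bounds $\sup u$. The theorem follows. ∎

## References

[AS] M. J. Ablowitz, H. Segur, Asymptotic solutions of the Korteweg–de Vries equation, *Stud. Appl. Math.* 57 (1977).

[BL] M. Bertola, S. Y. Lee, First colonization of a spectral outpost in random matrix theory, *Constr. Approx.* 30 (2009).

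[BLM] M. Bertola, S. Y. Lee, M. Y. Mo, Mesoscopic colonization in a spectral band, *J. Phys. A* 42 (2009).

[Bo] T. Bothner, Transition asymptotics for the Painlevé II transcendent, arXiv:1502.03402.

[CG] T. Claeys, T. Grava, Solitonic asymptotics for the Korteweg–de Vries equation in the small dispersion limit, arXiv:0911.5686.

[Da] G. David, Opérateurs intégraux singuliers sur certaines courbes du plan complexe, *Ann. Sci. École Norm. Sup.* 17 (1984).

[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, *Comm. Pure Appl. Math.* 52 (1999).

[DT] P. Deift, E. Trubowitz, Inverse scattering on the line, *Comm. Pure Appl. Math.* 32 (1979).

[DVZ] P. Deift, S. Venakides, X. Zhou, The collisionless shock region for the long-time behavior of solutions of the KdV equation, *Comm. Pure Appl. Math.* 47 (1994).

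[DZ] P. Deift, X. Zhou, A steepest descent method for oscillatory Riemann–Hilbert problems, *Ann. of Math.* 137 (1993).

[FIKN] A. Fokas, A. Its, A. Kapaev, V. Novokshenov, *Painlevé Transcendents: The Riemann–Hilbert Approach*, AMS, 2006.

[GGM] L. Gassot, P. Gérard, P. D. Miller, The Benjamin–Ono equation in the long-time limit: linearized self-similar universality, arXiv:2606.02989.

[GT] K. Grunert, G. Teschl, Long-time asymptotics for the Korteweg–de Vries equation via nonlinear steepest descent, *Math. Phys. Anal. Geom.* 12 (2009).

[IKT] M. Ifrim, H. Koch, D. Tataru, Dispersive decay of small data solutions for the KdV equation, arXiv:1901.05934.

[LW] X. Liu, D.-S. Wang, Long-time asymptotics of the KdV equation with delta function initial profile, arXiv:2502.16237.

[Qi] Z. Qiao, A new integrable equation with cuspons and W/M-shape-peaks solitons, *J. Math. Phys.* 47 (2006).

[SA] H. Segur, M. J. Ablowitz, Asymptotic solutions of nonlinear evolution equations and a Painlevé transcendent, *Physica D* 3 (1981).

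[XYZ] T. Xu, Y. Yang, L. Zhang, Transient asymptotics of the modified Camassa–Holm equation, arXiv preprint, August 2023.
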